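\documentclass[11pt,leqno]{amsart}
\usepackage{a4wide}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\w}{\omega}
\newcommand{\sub}{\subseteq}
\newcommand{\cf}{\mathsf{cf}}
\newcommand{\ch}{\mathsf{CH}}
\newcommand{\zfc}{\mathsf{ZFC}}
\newcommand{\Ref}{\mathsf{R}}
\newcommand{\Col}{\mathrm{Col}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\Str}{\mathbb{S}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\rest}{{\restriction}}
\newcommand{\ov}{\mathbin{\triangleleft}}
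\newcommand{\Ra}{\Rightarrow}

\begin{document}

\title{Productively Lindel\"of spaces are consistently Alster}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that after a strongly compact cardinal is L\'evy collapsed to $\aleph_2$, every regular productively Lindel\"of space is an Alster space, and every countable product of productively Lindel\"of spaces is Lindel\"of. Thus a question of Alster and a question of Michael consistently have positive answers, with no restriction on the size of the spaces.

In the presence of $\ch$, large cardinals cannot be avoided. A positive answer to either question for spaces of weight $\aleph_2$ is then equiconsistent with a weakly compact cardinal, and a positive answer for weight $\aleph_3$ implies Projective Determinacy.
\end{abstract}

\maketitle

\section{Introduction}

A space $X$ is \emph{productively Lindel\"of} if $X\times Y$ is Lindel\"of for every Lindel\"of space $Y$, and \emph{powerfully Lindel\"of} if $X^\w$ is Lindel\"of. An \emph{Alster cover} of $X$ is a family of $G_\delta$-sets such that each compact subset of $X$ lies in one of them, and $X$ is \emph{Alster} if every Alster cover has a countable subcover. These notions are linked by a theorem from 1988.

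\begin{theorem}[Alster \cite{Alster}]\label{t:Alster}\
\begin{enumerate}
\item[\textup{(1)}] Every regular Alster space is productively Lindel\"of and powerfully Lindel\"of.
\item[\textup{(2)}] Under $\ch$, every regular productively Lindel\"of space of weight $\le\aleph_1$ is Alster.
\end{enumerate}
\end{theorem}

Alster's property also governs the first-countable Lindel\"of scattered Hausdorff spaces, or FLS spaces. Gewand \cite{Gewand} showed that the regular ones are countable, while Banakh, Brian and R\'ios Herrej\'on \cite{BBR} found many uncountable ones by refining metrizable topologies. An FLS space is uncountable precisely when it is not Alster, and for these refined topologies the failure is always exposed by a product (Proposition~\ref{p:FLS}). Whether products expose every such failure among regular spaces is the first of two old questions:
\begin{itemize}
\item[(Q1)] (Alster) Is every regular productively Lindel\"of space Alster?
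\item[(Q2)] (Michael) Is every productively Lindel\"of space powerfully Lindel\"of?
\end{itemize}
See \cite{Alster,DTZ,MZ} for their history. A positive answer to (Q1) gives a positive answer to (Q2). It also gives a simple internal description of the productively Lindel\"of spaces, of the kind sought by Tamano. (Aurichi and Zdomskyy \cite{AZ} gave a $\zfc$ description that quantifies over Lindel\"of families of open covers.)

Earlier extensions of Theorem~\ref{t:Alster}(2) keep some restriction on $X$. Under $\ch$, the answer to (Q2) is positive if the Lindel\"of number of $X^\w$ is at most $\aleph_1$ (Burton and Tall \cite{BT}), if $X$ is sequential (Tall and Tsaban \cite{TT}), or if $X$ is countably tight (Medini and Zdomskyy \cite{MZ}). The last of these papers records that (Q2) was open under every set-theoretic assumption. We remove all restrictions.

\begin{theorem}\label{t:main}
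Let $\kappa$ be strongly compact. After the L\'evy collapse of $\kappa$ to $\aleph_2$ with countable conditions, a regular space is productively Lindel\"of if and only if it is Alster, and every countable product of productively Lindel\"of spaces is Lindel\"of.
\end{theorem}

The statement about products needs no separation axioms. The following also hold in this model:
\begin{itemize}
\item[$\bullet$] A regular Lindel\"of space is Alster if all its Tychonoff continuous images of weight $\le\aleph_1$ are Alster. (Theorem~\ref{t:reflect})
\item[$\bullet$] A regular space is productively Lindel\"of if its product with every Lindel\"of space of weight $\le\aleph_1$ is Lindel\"of. (Theorem~\ref{t:char})
\end{itemize}
Concerning the large cardinal, we prove:
\begin{itemize}
\item[$\bullet$] Under $\ch$, a positive answer to (Q2) refutes $\square(\theta)$ for every regular $\theta\ge\aleph_2$. (Theorem~\ref{t:square})
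\item[$\bullet$] The conjunction of $\ch$ with a positive answer to (Q1), or to (Q2), for spaces of weight $\le\aleph_2$ is equiconsistent with a weakly compact cardinal. (Corollary~\ref{c:wc})
\item[$\bullet$] Under $\ch$, a positive answer to (Q2) for spaces of weight $\le\aleph_3$ implies Projective Determinacy. (Corollary~\ref{c:PD})
\end{itemize}
So if a strongly compact cardinal is consistent, then $\zfc+\ch$ decides neither question. We do not treat Michael's other question, on products with the irrationals.

The L\'evy collapse of a large cardinal was applied to Lindel\"of spaces by Tall \cite{Tall}, and the related indestructible form of productivity was studied by Aurichi and Tall \cite{AT}. That approach concerns spaces which remain Lindel\"of after $\sigma$-closed forcing, and even the compact space $2^{\w_1}$ does not. Our argument never asks that $X$ remain Lindel\"of. It uses the forcing only to locate a compact subset of $X$ in the ground model.

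Section 2 fixes notation and quotes the results we need. Section 3 proves the reflection theorem behind Theorem~\ref{t:main}. Section 4 contains the construction that yields the lower bounds, and can be read independently of Section 3. Section 5 gives the forcing argument, draws the conclusions, and lists some questions.

\section{Preliminaries}

\subsection{Some notation}
No separation axioms are assumed unless stated. Regular and zero-dimensional spaces are $T_1$, so regular Lindel\"of spaces are Tychonoff. Limit ordinals are nonzero. A poset is \emph{$\sigma$-closed} if each decreasing $\w$-sequence has a lower bound.

Let $I=[0,1]$. For $s\sub\lambda$, let $\pi_s:I^\lambda\to I^s$ be the projection, and for $A\sub I^\lambda$ put
$$[A]_s=\pi_s^{-1}\big[\pi_s[A]\big].$$
If $A$ is compact and $s$ is countable, then $[A]_s$ is a closed $G_\delta$-set. A \emph{basic open set} in $I^\lambda$ is a product of relatively open intervals with rational endpoints, all equal to $I$ outside a finite set of coordinates, called its \emph{support}. We allow the empty set, so basic open sets are closed under finite intersections.

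\subsection{Products of Lindel\"of spaces}
The class of productively Lindel\"of spaces contains the compact spaces and is closed under continuous images and countable unions. It is the same whether the test space $Y$ is arbitrary or regular \cite[Lemma 1]{DTZ}. Separation axioms are also irrelevant to (Q2):

\begin{theorem}[Medini, Zdomskyy {\cite[Theorem 6.2]{MZ}}]\label{t:MZ}
Let $\lambda$ be infinite. If some productively Lindel\"of space of weight $\le\lambda$ is not powerfully Lindel\"of, then there is a zero-dimensional such space of weight $\le\lambda$.
\end{theorem}

An Alster space whose compact subsets are $G_\delta$ is $\sigma$-compact, since those subsets form an Alster cover. This applies to metrizable Alster spaces, and also to FLS spaces.

\begin{proposition}\label{p:FLS}
An FLS space is countable if and only if it is Alster. A submetrizable FLS space is countable if and only if it is productively Lindel\"of.
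\end{proposition}

\begin{proof}
Countable spaces have both properties. A compact subspace of an FLS space $X$ is regular, hence countable by \cite{Gewand}. Finite unions of basic neighborhoods of its points show that it is $G_\delta$. So if $X$ is Alster, it is countable.

Now let $X$ be productively Lindel\"of, and let $f$ be a continuous injection of $X$ into a metrizable space. Then $f[X]$ is second-countable. Each $A\sub X$ is homeomorphic to the closed subset $\{(x,y):f(x)=y\}$ of the Lindel\"of space $X\times f[A]$. So $X$ is hereditarily Lindel\"of and scattered, and therefore countable.
\end{proof}

\begin{remark}
Regularity cannot be dropped from (Q1). Let $X$ be the real line with open sets $U\setminus N$, where $U$ is Euclidean open and $N$ is countable. Its compact sets are finite and $G_\delta$, so $X$ is not Alster. Given a Lindel\"of space $Y$ and a cover of $X\times Y$ by rectangles $(U\setminus N)\times V$, countably many of the sets $U\times V$ cover $\mathbb R\times Y$. The corresponding original rectangles miss only points of countably many fibers $\{x\}\times Y$. Hence $X$ is productively Lindel\"of.
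\end{remark}

\subsection{Squares}
For a regular uncountable $\theta$, the principle $\square(\theta)$ says that there are clubs $C_\gamma\sub\gamma$, for limit $\gamma<\theta$, such that
\begin{itemize}
\item $C_\beta=C_\gamma\cap\beta$ whenever $\beta<\gamma$ is an accumulation point of $C_\gamma$;
\item no club $C\sub\theta$ satisfies $C\cap\gamma=C_\gamma$ at all its accumulation points $\gamma<\theta$.
\end{itemize}

\begin{theorem}\label{t:inner}\
\begin{enumerate}
\item[\textup{(1)}] \textup{(Jensen, Todorcevic; see \cite{Tod87})} If $\square(\w_2)$ fails, then $\w_2$ is weakly compact in $L$.
\item[\textup{(2)}] \textup{(Schimmerling \cite{Sch})} If $2^{\aleph_0}\le\aleph_2$ and both $\square(\w_2)$ and $\square(\w_3)$ fail, then Projective Determinacy holds.
\end{enumerate}
\end{theorem}

\section{Reflection of the Alster property}

For an infinite cardinal $\lambda$, let $\Sigma_\lambda$ be the set of subsets of $\lambda$ of size $\le\aleph_1$. We isolate what is needed from the large cardinal.

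\begin{definition}
The principle $\Ref(\lambda)$ states the following. For every family $(z_s)_{s\in\Sigma_\lambda}$ of functions $z_s:\lambda\to2$, there are a $\sigma$-closed poset $\QQ$ and a $\QQ$-name $\dot z$ for a function $\lambda\to2$ such that $\QQ$ forces: for every countable $N\sub\lambda$ there is $s\in\Sigma_\lambda$ with $N\sub s$ and $\dot z\rest N=z_s\rest N$.
\end{definition}

Here $\Sigma_\lambda$ always means the set computed in the ground model.

\begin{theorem}\label{t:reflect}
Assume $\Ref(\lambda)$, and let $X$ be a regular Lindel\"of space of weight $\le\lambda$. If every Tychonoff continuous image of $X$ of weight $\le\aleph_1$ is Alster, then $X$ is Alster.
\end{theorem}

The plan is as follows. If $X$ is not Alster, each small projection of $X$ contains a compact set witnessing this, but these sets need not lift to $X$. The principle $\Ref(\lambda)$ gives them a generic limit. The closure of the set of all possible positions of a piece of this limit is a compact set in the ground model. Such a set can never lie inside $X$. Yet if it never does, a diagonal argument in the style of Hurewicz contradicts the $\sigma$-compactness of a metrizable projection of $X$.

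\begin{proof}
We may assume that $X\sub I^\lambda$. Suppose that $\mathcal G$ is an Alster cover of $X$ with no countable subcover.

For each compact $C\sub X$, choose a countable $N_C\sub\lambda$ such that the closed $G_\delta$-set $Z_C=[C]_{N_C}$ has $X\cap Z_C$ contained in a member of $\mathcal G$. This is possible because $C\sub X\cap\bigcap_nW_n\in\mathcal G$ for some open sets $W_n\sub I^\lambda$, and each $W_n$ contains a finite union of basic open sets covering $C$. No countable family of sets $Z_C$ covers $X$.

For $s\in\Sigma_\lambda$, let $\Z_s=\{Z_C:N_C\sub s\}$. Call a subset of $I^\lambda$ \emph{$s$-small} if countably many members of $\Z_s$ cover it. Thus $X$ is not $s$-small.

\begin{claim}\label{cl:kernel}
For each $s\in\Sigma_\lambda$ there is a nonempty compact set $E_s\sub[X]_s$ such that, whenever $O$ is open and $O\cap E_s\ne\emptyset$, no member of $\Z_s$ contains $O\cap E_s$.
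\end{claim}

\begin{proof}
First suppose that $\pi_s^{-1}[H]$ is $s$-small for every compact $H\sub\pi_s[X]$. The countably many members of $\Z_s$ covering $\pi_s^{-1}[H]$ all depend on a single countable set of coordinates $N\sub s$, so they also cover $[\pi_s^{-1}[H]]_N$. Hence $H$ lies in a $G_\delta$-subset of $I^s$ whose preimage is $s$-small. As $\pi_s[X]$ is Alster, countably many of these $G_\delta$-sets cover it. Then $X$ is $s$-small, which is false.

So there is a compact $F\sub[X]_s$ that is not $s$-small. Let $E_s$ be the set of points of $F$ having no $s$-small neighborhood in $F$. This set is closed. Every compact subset of $F\setminus E_s$ is $s$-small, so $E_s\neq\emptyset$.

Suppose that $O$ is open and $y\in O\cap E_s\sub Z\in\Z_s$. Take a closed neighborhood $V\sub O$ of $y$. Since $Z$ is $G_\delta$, the set $(V\cap F)\setminus Z$ is $\sigma$-compact. It is contained in $F\setminus E_s$, so it is $s$-small. Then $V\cap F$ is $s$-small as well, contrary to $y\in E_s$.
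\end{proof}

Enumerate the family $\B$ of basic open sets as $\{B_\xi:\xi<\lambda\}$. Let $z_s(\xi)=1$ if and only if $B_\xi\cap E_s\neq\emptyset$. Take $\QQ$ and $\dot z$ as in $\Ref(\lambda)$, and let $\dot{\mathcal O}$ be a name for $\{B_\xi:\dot z(\xi)=1\}$. We use the following consequence, whose conclusion concerns only the ground model.
\begin{itemize}
\item[$(*)$] Let $\B^+,\B^-\sub\B$ and $N\sub\lambda$ be countable. If some condition forces that $\B^+\sub\dot{\mathcal O}$ and $\B^-\cap\dot{\mathcal O}=\emptyset$, then there is $s\in\Sigma_\lambda$ with $N\sub s$ such that $E_s$ meets every member of $\B^+$ and no member of $\B^-$.
\end{itemize}
To see this, apply the property of $\dot z$ to the union of $N$ with a countable set of indices for $\B^+\cup\B^-$.

Call a pair $p=(q,O)\in\QQ\times\B$ \emph{good} if $q\Vdash O\in\dot{\mathcal O}$. Since every $E_s$ is nonempty, $(*)$ shows that $(1_\QQ,I^\lambda)$ is good. For a good pair $p=(q,O)$, define the compact set
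$$T_p=I^\lambda\setminus\bigcup\{V\in\B:q\Vdash O\cap V\notin\dot{\mathcal O}\}.$$

\begin{claim}\label{cl:outside}
If $p$ is good, then $T_p\not\sub X$.
\end{claim}

\begin{proof}
Let $p=(q,O)$, and suppose that $C=T_p$ is contained in $X$. The set $I^\lambda\setminus Z_C$ is $\sigma$-compact and disjoint from $T_p$. So it is covered by a countable family $\V\sub\B$ such that $q\Vdash O\cap V\notin\dot{\mathcal O}$ for all $V\in\V$. By $(*)$, there is $s\supseteq N_C$ such that $E_s$ meets $O$ but misses $O\cap V$ for all $V\in\V$. Then $\emptyset\ne O\cap E_s\sub Z_C\in\Z_s$, contradicting Claim~\ref{cl:kernel}.
\end{proof}

For each good pair $p=(q,O)$, pick $y_p\in T_p\setminus X$. The open sets $\{x\in X:x(\xi)\ne y_p(\xi)\}$, for $\xi<\lambda$, cover the Lindel\"of space $X$. So there is a countable $M_p\sub\lambda$ with $y_p\notin[X]_{M_p}$. If $y_p\in V\in\B$, then $q$ does not force $O\cap V\notin\dot{\mathcal O}$, so we can choose a good pair
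$$p^V=(q',O\cap V)\quad\text{with } q'\le q.$$

Only countably many basic open sets have support in a given countable set. Closing off in $\w$ steps, we therefore obtain a countable $N\sub\lambda$ and a countable set $\mathcal P$ of good pairs containing $(1_\QQ,I^\lambda)$ such that, for every $p\in\mathcal P$,
\begin{itemize}
\item $M_p\sub N$, and
\item $p^V\in\mathcal P$ whenever $V\in\B$ contains $y_p$ and has support in $N$.
\end{itemize}

The space $\pi_N[X]$ is metrizable and Alster, hence $\sigma$-compact. Write $[X]_N=\bigcup_{m\in\w}Q_m$, where each $Q_m=[Q_m]_N$ is compact. We define pairs $p_m=(q_m,O_m)\in\mathcal P$, starting with $p_0=(1_\QQ,I^\lambda)$. Given $p_m$, we have $y_{p_m}\notin[X]_N$, because $M_{p_m}\sub N$. So $y_{p_m}$ has a basic neighborhood $V$, with support in $N$, whose closure misses $Q_m$. Let $p_{m+1}=(p_m)^V$. Then
$$q_{m+1}\le q_m,\qquad O_{m+1}\sub O_m,\qquad \overline{O_{m+1}}\cap Q_m=\emptyset.$$

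A lower bound for the conditions $q_m$ forces $O_m\in\dot{\mathcal O}$ for all $m$. By $(*)$, there is $s\supseteq N$ such that $E_s$ meets every $O_m$. By compactness, there is a point in $E_s\cap\bigcap_m\overline{O_m}$. This point belongs to no $Q_m$. But $E_s\sub[X]_s\sub[X]_N=\bigcup_mQ_m$, a contradiction.
\end{proof}

\section{A construction from a square sequence}

This section supplies the lower bounds on consistency strength.

\begin{theorem}\label{t:square}
Assume $\ch$ and $\square(\theta)$, where $\theta\ge\w_2$ is regular. Then there is a zero-dimensional productively Lindel\"of space of weight $\le\theta$ that is not powerfully Lindel\"of.
\end{theorem}

We build a compact space $K$ in which each point has a height below $\theta$ and a type in $2^\w$. As with the height functions of \cite{BBR} and the Michael sequences of \cite{Moore}, the Lindel\"of property is controlled by what happens at heights of uncountable cofinality. The hypotheses of the theorem are in force throughout the section.

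\subsection{Labels and distances}
The next two lemmas adapt known arguments. The first is a splitting argument of the kind used by Brodsky and Rinot \cite{BR}. The second produces a subadditive function like those of Todorcevic \cite{Tod07}, by the recursion used for indexed squares by Lambie-Hanson and L\"ucke \cite{LL}. We give proofs because we need both to use the same labels.

\begin{lemma}\label{l:labels}
To each limit $\gamma<\theta$ one can assign a set $A_\gamma\sub\gamma$ of limit ordinals and a \emph{label} $(\iota(\gamma),\nu(\gamma))\in\w_1\times\w$ so that:
\begin{enumerate}
\item[\textup{(A1)}] $A_\gamma$ is closed in $\gamma$, and is unbounded in $\gamma$ if $\cf(\gamma)>\w$;
\item[\textup{(A2)}] if $\beta\in A_\gamma$, then $A_\beta=A_\gamma\cap\beta$, and $\beta$ has the same label as $\gamma$;
\item[\textup{(A3)}] for every unbounded $U\sub\theta$ and every $(i,n)\in\w_1\times\w$, there is $\delta<\theta$ with cofinality $\w_1$ and label $(i,n)$ such that $(U\cap\delta)\setminus A_\delta$ is unbounded in $\delta$.
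\end{enumerate}
\end{lemma}

\begin{proof}
Let $(C_\gamma)$ witness $\square(\theta)$, and let $A'_\gamma$ be the set of accumulation points of $C_\gamma$ below $\gamma$. We first show:
\begin{itemize}
\item[$(\dagger)$] If $U\sub\theta$ is unbounded, then $(U\cap\delta)\setminus A'_\delta$ is unbounded in $\delta$ for club many $\delta$.
\end{itemize}
Otherwise, Fodor's Lemma gives $\beta<\theta$ and a stationary set $T$ of accumulation points of $U$ above $\beta$ such that $U\cap(\beta,\delta)\sub A'_\delta$ for all $\delta\in T$. For $\delta<\delta'$ in $T$, the ordinal $\delta$ is then an accumulation point of $C_{\delta'}$, so $C_\delta=C_{\delta'}\cap\delta$. The club $\bigcup_{\delta\in T}C_\delta$ contradicts the second clause of $\square(\theta)$.

Let $S_{\xi,\eta}$ be the set of $\delta<\theta$ of cofinality $\w_1$ such that $\eta$ is the least element of $A'_\delta$ above $\xi$. We claim that for some $\xi$, the set $S_{\xi,\eta}$ is stationary for unboundedly many $\eta$. If not, choose $f:\theta\to\theta$ such that $S_{\xi,\eta}$ is nonstationary for all $\eta\ge f(\xi)$. There is a club $D$ of limit ordinals, each closed under $f$, such that $\delta\notin S_{\xi,\eta}$ whenever $\delta\in D$, $\xi,\eta<\delta$ and $\eta\ge f(\xi)$. Let $\delta\in D$ have cofinality $\w_1$, and let $\gamma\in D\cap\delta$. For each $\xi<\gamma$, the least element of $A'_\delta$ above $\xi$ is less than $f(\xi)<\gamma$. Hence $\gamma\in A'_\delta$. So $D\cap\delta\sub A'_\delta$ for stationarily many $\delta$, contrary to $(\dagger)$.

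Fix $\xi$ as in the claim. Put $A_\gamma=A'_\gamma$ for $\gamma\le\xi$, and $A_\gamma=A'_\gamma\setminus(\xi+1)$ for $\gamma>\xi$. The ordinal $\min(A_\gamma\cup\{\gamma\})$ is the same for $\gamma$ as for every member of $A_\gamma$, and it equals $\eta$ for $\gamma\in S_{\xi,\eta}$. Let the label of $\gamma$ be a function of this ordinal, chosen so that every label is given to some $\eta$ with $S_{\xi,\eta}$ stationary. Then (A1) and (A2) hold, and (A3) follows from $(\dagger)$.
\end{proof}

A limit ordinal $\gamma<\theta$ is \emph{of the first kind} if $A_\gamma$ is unbounded in $\gamma$, and \emph{of the second kind} otherwise. In the second case $\cf(\gamma)=\w$, and we fix a sequence $\gamma_0<\gamma_1<\cdots$ cofinal in $\gamma$, with $\gamma_0=\max A_\gamma$ if $A_\gamma\ne\emptyset$.

\begin{lemma}\label{l:d}
There are numbers $d(\alpha,\gamma)\in\w$, for $\alpha<\gamma<\theta$, such that:
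\begin{enumerate}
\item[\textup{(D1)}] if $\alpha<\beta<\gamma$ and $k\ge d(\beta,\gamma)$, then $d(\alpha,\beta)\le k$ if and only if $d(\alpha,\gamma)\le k$;
\item[\textup{(D2)}] $d(\beta,\gamma)=\nu(\gamma)$ for all $\beta\in A_\gamma$;
\item[\textup{(D3)}] $d$ is unbounded on the pairs from any unbounded subset of $\theta$.
\end{enumerate}
\end{lemma}

\begin{proof}
By recursion on $\gamma$, we define sets $D_0(\gamma)\sub D_1(\gamma)\sub\cdots$, closed in $\gamma$ and with union $\gamma$, such that:
\begin{enumerate}
\item[(a)] if $\beta\in D_k(\gamma)$, then $D_k(\beta)=D_k(\gamma)\cap\beta$;
\item[(b)] if $\gamma$ is a limit, then $A_\gamma\sub D_{\nu(\gamma)}(\gamma)$, and $D_k(\gamma)=\emptyset$ for $k<\nu(\gamma)$.
\end{enumerate}
Let $D_k(0)=\emptyset$ and $D_k(\beta+1)=D_k(\beta)\cup\{\beta\}$.

If $\gamma$ is of the first kind, let $D_k(\gamma)=\bigcup_{\beta\in A_\gamma}D_k(\beta)$. By (A2), (a) and (b), we have $D_k(\gamma)\cap\beta=D_k(\beta)$ for all $\beta\in A_\gamma$, and the requirements follow.

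If $\gamma$ is of the second kind, choose $\nu(\gamma)=k_0<k_1<\cdots$ with $\gamma_j\in D_{k_{j+1}}(\gamma_{j+1})$. Let $D_k(\gamma)=\emptyset$ for $k<k_0$, and let
$$D_k(\gamma)=D_k(\gamma_j)\cup\{\gamma_j\}\quad\text{for } k_j\le k<k_{j+1}.$$
These sets are closed and satisfy (a). They increase by the choice of the $k_j$. Their union contains each $\gamma_j$, so it is $\gamma$ by (a). Finally (b) holds, since a nonempty $A_\gamma$ equals $A_{\gamma_0}\cup\{\gamma_0\}$ and then $\nu(\gamma_0)=\nu(\gamma)$.

Put $d(\alpha,\gamma)=\min\{k:\alpha\in D_k(\gamma)\}$. Then (a) and (b) give (D1) and (D2). Suppose that $d\le k$ on the pairs from an unbounded set $U$. Then $D=\bigcup_{\gamma\in U}D_k(\gamma)$ is a club, and $D\cap\delta=D_k(\delta)$ for all $\delta\in D$. By (A3), $D$ has an accumulation point $\delta$ with $\nu(\delta)>k$. This contradicts (b), and (D3) follows.
\end{proof}

\subsection{Strings}
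For $s,t\in2^\w$, write $s=^*t$ if they differ in only finitely many places. Fix $b_0,b_1,\ldots\in2^\w$ with $b_j\ne^*b_l$ for $j\ne l$, and put
$$B_n=\{s\in2^\w:s=^*b_j\text{ for some }j\ge n\}.$$
These sets are countable and dense, and they decrease to the empty set. Using $\ch$, enumerate $2^\w$ as $\{r_\xi:\xi<\w_1\}$.

\begin{lemma}\label{l:maps}
For each $(i,n)\in\w_1\times\w$ there is a continuous map $\varphi_{i,n}:2^\w\to2^\w$ such that $\varphi_{i,n}[B_m]\sub B_m$ for all $m$, and $\varphi_{i,n}(r_\xi)\in B_n$ for all $\xi<i$.
\end{lemma}

\begin{proof}
List $B_0\cup\{r_\xi:\xi<i\}$ without repetition as $\{u_l:l\in\w\}$. Let $m_l=\max\{j,n\}$ if $u_l=^*b_j$, and let $m_l=n$ if $u_l\notin B_0$. It suffices to arrange that $\varphi_{i,n}(u_l)\in B_{m_l}$ for all $l$.

Start with a constant map $\psi_0$. Given $\psi_l$, choose a clopen set $V$ containing $u_l$ but no earlier $u_{l'}$. Choose $e\in2^\w$ beginning with $l$ zeros such that $\psi_l(u_l)+e\in B_{m_l}$, where addition is modulo $2$. Let $\psi_{l+1}$ equal $\psi_l+e$ on $V$ and $\psi_l$ elsewhere. The maps $\psi_l$ converge uniformly to a map as required.
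\end{proof}

For $r\in2^\w$, let $\Omega(r)$ be the least set containing $r$ that is closed under $=^*$ and under all the maps $\varphi_{i,n}$. \emph{This set is countable.} Indeed, each $r_\xi$ has only countably many images: those with $i>\xi$ lie in $B_0$, and there are only countably many pairs $(i,n)$ with $i\le\xi$. Note also that $r\in B_n$ implies $\Omega(r)\sub B_n$.

Let $\Str=2^{\le\w}$ be the set of finite and infinite binary strings. Write $|s|$ for the length of $s$, and $s\sqsubseteq t$ if $t$ extends $s$. Give $\Str$ the topology generated by the sets $\{s:\sigma\sqsubseteq s\}$, for finite $\sigma$, and their complements. It is compact, metrizable and zero-dimensional. The finite strings are isolated, the sets $\{s:|s|\le k\}$ are clopen, and the relation $\sqsubseteq$ is closed.

Let $s\ov t$ be the string of length $\max\{|s|,|t|\}$ that agrees with $s$ below $|s|$ and with $t$ elsewhere. This operation is associative and continuous. If $s$ is finite and $t$ is infinite, then $s\ov t=^*t$.

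Extend each $\varphi_{i,n}$ to a continuous length-preserving map of $\Str$ by sending a finite string $s$ to the first $|s|$ terms of $\varphi_{i,n}(s^\frown000\ldots)$. For a limit ordinal $\gamma$, put $\varphi_\gamma=\varphi_{\iota(\gamma),\nu(\gamma)}$.

\subsection{The compact space}
Let $\gamma<\theta$, and let $x$ be a sequence of strings of length at least $\gamma$. For $\alpha<\gamma$, let $x^\gamma(\alpha)$ be $x(\alpha)$ if $|x(\alpha)|>d(\alpha,\gamma)$, and the empty string otherwise. The \emph{demands of $x$ at $\gamma$} are the following strings:
\begin{itemize}
\item none, if $\gamma=0$;
\item $x^\gamma(\beta)$, if $\gamma=\beta+1$;
\item $x^\gamma(\beta)$ for $\beta\in A_\gamma$, if $\gamma$ is of the first kind;
\item $x^\gamma(\gamma_0)\ov\varphi_\gamma(x^\gamma(\gamma_1))\ov\cdots\ov\varphi_\gamma(x^\gamma(\gamma_j))$ for $j\in\w$, if $\gamma$ is of the second kind.
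\end{itemize}
Each demand is a continuous function of $x\rest\gamma$. For $\eta\le\theta$, let $K_\eta$ be the set of $x\in\Str^\eta$ such that, for all $\gamma<\eta$:
\begin{enumerate}
\item[(K1)] if $\alpha<\gamma$ and $|x(\gamma)|\le k<\w$, then $|x(\alpha)|\le k$ if and only if $d(\alpha,\gamma)\le k$;
\item[(K2)] $x(\gamma)$ extends all the demands of $x$ at $\gamma$.
\end{enumerate}
These conditions are closed, so $K=K_\theta$ is compact.

By (K1), if $x(\gamma)$ is finite then so are all earlier coordinates. No $x\in K$ has only finite coordinates. For otherwise unboundedly many would have the same length $k$, and (K1) would contradict (D3). So each $x\in K$ has a \emph{height} $h(x)<\theta$, such that $x(\gamma)$ is infinite exactly for $\gamma\ge h(x)$. The \emph{type} of $x$ is $\tau(x)=x(h(x))\in2^\w$.

\begin{lemma}\label{l:demands}
Let $\gamma<\theta$ and $x\in K_\gamma$. The demands of $x$ at $\gamma$ form a chain under $\sqsubseteq$. Let $g$ be their union. If $x$ has an infinite coordinate, the first being $x(\rho)$, then $g$ is infinite, and:
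\begin{enumerate}
\item[\textup{(1)}] if $\gamma=\beta+1$, then $g=x(\beta)$;
\item[\textup{(2)}] if $\gamma$ is of the first kind, then $g=x(\beta)$ for every $\beta\in A_\gamma\setminus\rho$;
\item[\textup{(3)}] if $\gamma$ is of the second kind and $j$ is least with $\gamma_j\ge\rho$, then $g=x(\gamma_0)$ if $j=0$, and $g=^*\varphi_\gamma(x(\gamma_j))$ if $j>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The chain property needs proof only when $\gamma$ is of the first kind. By (A2) and (D2), it suffices to show that for every limit $\beta<\gamma$,
$$\alpha\in A_\beta\ \text{ and }\ |x(\alpha)|>\nu(\beta)\quad\text{imply}\quad x(\alpha)\sqsubseteq x(\beta).$$
We use induction on $\beta$. If $\beta$ is of the first kind, or of the second kind with $\alpha=\beta_0$, this follows from (K2) and (D2). Otherwise $\alpha\in A_{\beta_0}$, so $x(\alpha)\sqsubseteq x(\beta_0)$ by induction. Then $|x(\beta_0)|>\nu(\beta)$, and hence $x(\beta_0)\sqsubseteq x(\beta)$.

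The remaining assertions follow from the definition of the demands, since $x(\alpha)$ is finite for $\alpha<\rho$, and $x^\gamma(\alpha)=x(\alpha)$ is infinite for $\rho\le\alpha<\gamma$.
\end{proof}

For $x\in K$ and $\gamma>h(x)$, condition (K2) says that $x(\gamma)$ equals the infinite string $g$ of this lemma. By induction on $\gamma$,
\begin{equation}\label{e:orbit}
x(\gamma)\in\Omega(\tau(x))\quad\text{for all }x\in K\text{ and }\gamma\ge h(x).
\end{equation}

\begin{lemma}\label{l:points}
For every limit $\delta<\theta$ there is $t\in K_\delta$ such that, for every $b\in2^\w$, some $x\in K$ has $x\rest\delta=t$, $h(x)=\delta$ and $\tau(x)=b$.
\end{lemma}

\begin{proof}
We define $t$ recursively so that $|t(\gamma)|=d(\gamma,\delta)$. Then (K1) is just (D1). Suppose that $\alpha<\gamma<\delta$ and $t^\gamma(\alpha)$ is nonempty, so that $d(\alpha,\delta)>d(\alpha,\gamma)$. By (D1) we have $d(\alpha,\delta)\le\max\{d(\alpha,\gamma),d(\gamma,\delta)\}$, and so $d(\alpha,\delta)\le d(\gamma,\delta)$. Thus the demands at $\gamma$ form a chain of strings of length $\le d(\gamma,\delta)$, and we can choose $t(\gamma)$ to extend them.

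All demands of $t$ at $\delta$ are empty, so we may put $x(\delta)=b$. For $\gamma>\delta$, let $x(\gamma)$ be the infinite string given by Lemma~\ref{l:demands}. Condition (K1) is vacuous for $\gamma\ge\delta$.
\end{proof}

\subsection{The productive subspaces}
For $n\in\w$, and for $\delta<\theta$ of uncountable cofinality, put
$$H_{n,\delta}=\{x\in K:h(x)=\delta\text{ and }\tau(x)\in B_n\},\qquad L_n=\bigcup_{\cf(\delta)>\w}H_{n,\delta}.$$

\begin{lemma}\label{l:limit}
Let $\cf(\delta)>\w$. Then $H_{n,\delta}$ is $\sigma$-compact. Moreover, suppose that $P\sub K$ is Lindel\"of, and that for each $\alpha<\delta$ some $x\in P$ has $h(x)>\alpha$ and $x(\delta)\in B_n$. Then $P$ meets $H_{n,\delta}$.
\end{lemma}

\begin{proof}
For $b\in B_n$, $k\ge\nu(\delta)$ and $\beta\in A_\delta$, consider the closed set
$$F(b,k,\beta)=\{x\in K:x(\delta)=b\text{ and }|x(\beta)|\le k\}.$$
By (A2), (D2) and (K1), these sets decrease as $\beta$ increases. There are only countably many pairs $(b,k)$, and $A_\delta$ has uncountable cofinality. It follows that
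$$H_{n,\delta}=\bigcup_{b,k}\ \bigcap_{\beta\in A_\delta}F(b,k,\beta),$$
which is $\sigma$-compact.

For each $\beta\in A_\delta$, the set $P$ meets $F(b,k,\beta)$ for some $(b,k)$. One pair works for unboundedly many $\beta$, and hence for all. Since $P$ is Lindel\"of, it meets $\bigcap_{\beta\in A_\delta}F(b,k,\beta)$.
\end{proof}

\begin{lemma}\label{l:catch}
If $P\sub K$ is Lindel\"of and $h[P]$ is unbounded in $\theta$, then $P$ meets every $L_n$.
\end{lemma}

\begin{proof}
Since $2^{\aleph_0}<\theta$, there is $r\in2^\w$ for which $U=\{h(x):x\in P,\ \tau(x)=r\}$ is unbounded. Choose $i<\w_1$ with $\Omega(r)\sub\{r_\xi:\xi<i\}$. Take $\delta$ as in (A3), for $U$ and the label $(i,n)$.

Let $x\in P$ have type $r$, with $\min A_\delta<h(x)<\delta$ and $h(x)\notin A_\delta$. The heights of such points are unbounded in $\delta$. Let $\gamma$ be the least element of $A_\delta$ above $h(x)$. Since $A_\delta$ is closed, the set $A_\gamma=A_\delta\cap\gamma$ has a maximum, and it lies below $h(x)$. So $\gamma$ is of the second kind, $\gamma_0<h(x)$, and $\varphi_\gamma=\varphi_{i,n}$. By Lemma~\ref{l:demands},
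$$x(\delta)=x(\gamma)=^*\varphi_{i,n}(x(\gamma_j))$$
for some $\gamma_j\ge h(x)$. Now $x(\gamma_j)\in\Omega(r)$ by \eqref{e:orbit}, so $x(\delta)\in B_n$ by the choice of $i$. Lemma~\ref{l:limit} shows that $P$ meets $H_{n,\delta}$.
\end{proof}

\begin{lemma}\label{l:productive}
Each $L_n$ is productively Lindel\"of.
\end{lemma}

\begin{proof}
Let $Y$ be Lindel\"of. For a family $\U$ of open subsets of $K\times Y$, let $P(\U)\sub K$ be the projection of $(K\times Y)\setminus\bigcup\U$. It is Lindel\"of, since $K\times Y$ is. A set $A\sub K$ misses $P(\U)$ exactly when $\U$ covers $A\times Y$.

Let $L_n^\alpha=\{x\in L_n:h(x)\le\alpha\}$. We show by induction on $\alpha<\theta$ that $L_n^\alpha\times Y$ is Lindel\"of. If $\cf(\alpha)\le\w$, then $L_n^\alpha$ is the union of countably many sets $L_n^\beta$ with $\beta<\alpha$. Suppose that $\cf(\alpha)>\w$, and let $\U$ cover $L_n^\alpha\times Y$. As $H_{n,\alpha}$ is $\sigma$-compact, some countable $\V\sub\U$ covers $H_{n,\alpha}\times Y$. By Lemma~\ref{l:limit}, there is $\beta<\alpha$ such that no $x\in P(\V)$ has both $h(x)>\beta$ and $x(\alpha)\in B_n$. By \eqref{e:orbit}, every $x\in L_n^\alpha$ has $x(\alpha)\in B_n$. So $\V$ covers $(L_n^\alpha\setminus L_n^\beta)\times Y$, and the inductive hypothesis takes care of $L_n^\beta\times Y$.

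Now let $\U$ cover $L_n\times Y$. Then $P(\U)$ misses $L_n$, so by Lemma~\ref{l:catch} its heights are bounded by some $\alpha<\theta$. Thus $\U$ covers $W\times Y$, where
$$W=\{x\in K:h(x)>\alpha\}=\{x\in K:|x(\alpha)|<\w\}.$$
The set $W$ is $\sigma$-compact, and $L_n\sub W\cup L_n^\alpha$. Hence countably many members of $\U$ cover $L_n\times Y$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:square}]
Let $X$ be the topological sum of the spaces $L_n$. It is zero-dimensional, has weight $\le\theta$, and is productively Lindel\"of by Lemma~\ref{l:productive}. The product $\prod_nL_n$ is closed in $X^\w$. For $\delta<\theta$, let
$$G_\delta=\Big\{(x_n)_{n\in\w}\in\prod_nL_n:\ x_n\rest\delta\ne x_0\rest\delta\text{ for some }n\Big\}.$$
These open sets increase with $\delta$. They cover the product, because $\bigcap_nB_n=\emptyset$ and hence $\bigcap_nL_n=\emptyset$. But for each $\delta$ of uncountable cofinality, Lemma~\ref{l:points} gives points $x_n\in H_{n,\delta}$ with a common restriction to $\delta$. So no single $G_\delta$ covers the product. As $\theta$ is regular and uncountable, $X^\w$ is not Lindel\"of.
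\end{proof}

\section{Characterizing productively Lindel\"of spaces}

We first combine Theorem~\ref{t:reflect} with Alster's theorem.

\begin{theorem}\label{t:char}
Assume $\ch$ and $\Ref(\lambda)$. For a regular Lindel\"of space $X$ of weight $\le\lambda$, the following conditions are equivalent:
\begin{enumerate}
\item[\textup{(1)}] $X$ is Alster;
\item[\textup{(2)}] $X$ is productively Lindel\"of;
\item[\textup{(3)}] $X\times Y$ is Lindel\"of for every Lindel\"of subspace $Y$ of $2^{\w_1}$;
\item[\textup{(4)}] every Tychonoff continuous image of $X$ of weight $\le\aleph_1$ is Alster.
\end{enumerate}
\end{theorem}

\begin{proof}
Theorem~\ref{t:Alster}(1) gives $(1)\Ra(2)$, the implication $(2)\Ra(3)$ is trivial, and $(4)\Ra(1)$ is Theorem~\ref{t:reflect}.

$(3)\Ra(4)$ Let $X'$ be an image as in (4). It also satisfies (3). By Theorem~\ref{t:Alster}(2), it suffices to show that $X'$ is productively Lindel\"of. Fix a base of $X'$ of size $\le\aleph_1$, a Lindel\"of space $Y$, and a cover of $X'\times Y$ by open rectangles whose first sides belong to this base.

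For each $x\in X'$, choose countably many of these rectangles that cover $\{x\}\times Y$ and whose first sides contain $x$. They also cover $G_x\times Y$, where $G_x$ is the intersection of their first sides. By $\ch$ there are at most $\aleph_1$ different sets $G_x$. So our cover has a subcover $\{U_\xi\times V_\xi:\xi<\w_1\}$.

Following \cite[Lemma 1]{DTZ}, put $a_y=\{\xi:y\in V_\xi\}$, and let $Y'\sub2^{\w_1}$ consist of all supersets of the sets $a_y$, for $y\in Y$. The supersets of $a_y$ form a compact set, and any open set containing them contains all supersets of some finite subset of $a_y$. So $Y'$ is the image of $Y$ under a compact-valued upper semicontinuous map, and is Lindel\"of. The open sets $U_\xi\times\{a:\xi\in a\}$ cover $X'\times Y'$. By (3), countably many of them do, and the corresponding rectangles $U_\xi\times V_\xi$ cover $X'\times Y$.
\end{proof}

It remains to obtain $\Ref(\lambda)$. Let $\Col(\w_1,{<}\kappa)$ be the L\'evy collapse with countable conditions. For inaccessible $\kappa$ it is $\sigma$-closed, and it forces $\ch$ and $\kappa=\w_2$. The next proof uses the standard technique of lifting elementary embeddings, for which see \cite{Cummings}.

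\begin{lemma}\label{l:collapse}
Let $G$ be generic for $\Col(\w_1,{<}\kappa)$ over $V$.
\begin{enumerate}
\item[\textup{(1)}] If $\kappa$ is strongly compact, then $\Ref(\lambda)$ holds in $V[G]$ for every infinite cardinal $\lambda$.
\item[\textup{(2)}] If $\kappa$ is weakly compact, then $\Ref(\w_2)$ holds in $V[G]$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) If $\lambda\le\w_1$, then $z_\lambda$ itself is a witness, so assume that $\lambda\ge\kappa$. In $V$, let $j:V\to M$ be the ultrapower by a fine $\kappa$-complete ultrafilter on $[\lambda]^{<\kappa}$. Its critical point is $\kappa$, the model $M$ is closed under countable sequences, and there is $t\in M$ with
$$j[\lambda]\sub t\sub j(\lambda)\quad\text{and}\quad|t|^M<j(\kappa).$$
We have $j(\Col(\w_1,{<}\kappa))\cong\Col(\w_1,{<}\kappa)\times\QQ$, where $\QQ$ is the part of the collapse on the interval $[\kappa,j(\kappa))$. The poset $\QQ$ is $\sigma$-closed in $V$, and hence in $V[G]$.

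Let $\vec z=(z_s)_{s\in\Sigma_\lambda}\in V[G]$, and let $H$ be $\QQ$-generic over $V[G]$. Since $j$ fixes every condition in $G$, it extends to an elementary embedding $j:V[G]\to M[G\times H]$. In the target model $|t|\le\aleph_1$, so $t\in j(\Sigma_\lambda)$. Define $z:\lambda\to2$ in $V[G][H]$ by
$$z(\xi)=j(\vec z\,)_t\big(j(\xi)\big).$$
Let $N\sub\lambda$ be countable. By $\sigma$-closure, $N$ and $w=z\rest N$ belong to $V[G]$. As $N$ is countable, $j(N)=j[N]\sub t$, and $j(w)=j(\vec z\,)_t\rest j(N)$. By elementarity, there is $s\in\Sigma_\lambda$ with $N\sub s$ and $w=z_s\rest N$. So $\QQ$ and a name for $z$ witness $\Ref(\lambda)$ for $\vec z$.

(2) Here we use only the functions $z_\alpha$ indexed by ordinals $\alpha<\kappa$. The sequence $\vec z=(z_\alpha)_{\alpha<\kappa}$ has a name of hereditary size $\kappa$. By weak compactness, there are transitive models $M_0$ and $M_1$ of $\zfc$ without Power Set, closed under sequences of length $<\kappa$, such that $M_0$ contains $V_\kappa$ and this name, and there is an elementary $j:M_0\to M_1$ with critical point $\kappa$.

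Define $\QQ$ as before. For $H$ that is $\QQ$-generic over $V[G]$, extend $j$ to $j:M_0[G]\to M_1[G\times H]$, and put $z=j(\vec z\,)_\kappa\rest\kappa$. If $N\sub\kappa$ is countable, then $N$ and $w=z\rest N$ lie in $V_\kappa$, so they belong to $M_0$ and are fixed by $j$. In $M_1[G\times H]$, the ordinal $\alpha=\kappa$ satisfies $N\sub\alpha<j(\kappa)$ and $j(\vec z\,)_\alpha\rest N=w$. By elementarity, some $\alpha<\kappa$ satisfies $N\sub\alpha$ and $z_\alpha\rest N=w$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
In the extension, $\ch$ holds and $\Ref(\lambda)$ holds for all $\lambda$. By Theorem~\ref{t:char}, a regular space is productively Lindel\"of if and only if it is Alster. By Theorem~\ref{t:Alster}(1), such a space is powerfully Lindel\"of. By Theorem~\ref{t:MZ}, every productively Lindel\"of space is therefore powerfully Lindel\"of.

Finally, let $X_n$ be productively Lindel\"of for $n\in\w$. Their topological sum $X$ is productively Lindel\"of, and $\prod_nX_n$ is closed in $X^\w$. So $\prod_nX_n$ is Lindel\"of.
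\end{proof}

For the first weight not covered by Alster's theorem, the consistency strength can be computed exactly.

\begin{corollary}\label{c:wc}
The following are equiconsistent over $\zfc$:
\begin{enumerate}
\item[\textup{(1)}] there is a weakly compact cardinal;
\item[\textup{(2)}] $\ch$ holds, and every regular productively Lindel\"of space of weight $\le\aleph_2$ is Alster;
\item[\textup{(3)}] $\ch$ holds, and every productively Lindel\"of space of weight $\le\aleph_2$ is powerfully Lindel\"of.
\end{enumerate}
\end{corollary}

\begin{proof}
By Lemma~\ref{l:collapse}(2) and Theorem~\ref{t:char}, collapsing a weakly compact cardinal gives a model of (2). Statement (2) implies (3), by Theorems~\ref{t:Alster}(1) and~\ref{t:MZ}. By Theorem~\ref{t:square}, statement (3) implies that $\square(\w_2)$ fails. Then (1) holds in $L$, by Theorem~\ref{t:inner}(1).
\end{proof}

\begin{corollary}\label{c:PD}
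Assume $\ch$. If every productively Lindel\"of space of weight $\le\aleph_3$ is powerfully Lindel\"of, then Projective Determinacy holds.
\end{corollary}

\begin{proof}
By Theorem~\ref{t:square}, both $\square(\w_2)$ and $\square(\w_3)$ fail. Apply Theorem~\ref{t:inner}(2).
\end{proof}

Both our upper and our lower bounds use $\ch$, which leaves the following open.

\begin{question}
Is a positive answer to \textup{(Q1)} or \textup{(Q2)} consistent with the failure of $\ch$? Does Martin's Maximum imply a positive answer to \textup{(Q2)}?
\end{question}

Theorem~\ref{t:main} does not give the Alster property for non-regular spaces. We therefore do not know whether submetrizability can be removed from Proposition~\ref{p:FLS}.

\begin{question}
Is every productively Lindel\"of FLS space countable?
\end{question}

\end{document}
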